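\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\be}{\mathbf e}
\newcommand{\bK}{\mathbf K}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathcal T}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\br}[1]{\langle#1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Chaotic Advection in Random Porous Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The permeability of a porous material is the mean of the steady Stokes flow that solves the cell problem. We prove that in a random material this flow is chaotic. The material fills $\R^3$ and has an independent random inclusion in each cell of a lattice. The porosity is arbitrary, and the walls carry a Gaussian roughness whose amplitude may be as small as one likes. Almost every streamline with nonzero mean velocity is shown to have a positive Lyapunov exponent, so the whole Darcy flux is carried by chaotic streamlines. For these materials, this answers the question of Lester, Metcalfe and Trefry whether chaotic advection is inherent to porous media flow. The proof rests on a unique continuation theorem at rough walls and on an iterative construction that cancels the far field of a deformed grain by exponentially small deformations of the other grains.
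\end{abstract}

Classification: 76S05, 35B27, 37H15, 76D07

\section{Introduction}
Darcy's law states that the mean flux through a porous material is linear in the mean pressure gradient. It was derived from the Stokes equations by L.~Tartar \cite{Ta} and G.~Allaire \cite{Al} for periodic materials, and by A.~Beliaev and S.~Kozlov \cite{BK} for random ones. In each case the permeability is the average of the solution of a cell problem. M.~Avellaneda and S.~Torquato \cite{AT} and M.-J.~Y.~Ou \cite{Ou} related it to a Stieltjes measure of viscous relaxation times. C.~Bi, M.-J.~Y.~Ou and S.~Zhang \cite{BOZ} studied its dependence on the microstructure through an integral representation for periodic arrays of inclusions.

These results concern the mean of the flow. Mixing and reaction in the pores depend on what the microstructure does to individual streamlines. D.~Lester, G.~Metcalfe and M.~Trefry \cite{LMT} asked whether chaotic advection is inherent to steady flow in three-dimensional porous media. They argued that it is, from the topology of the walls and from a model in which the pores act as independently rotated baker's maps. Exponential stretching has since been computed in some crystalline packings \cite{TLLM} and measured in random ones \cite{HLTML,SLMLM}; see \cite{LHML} for the present physical theory. To our knowledge it has not been proved for the Stokes flow in a random porous medium.

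The known proofs of Lagrangian chaos in random fluids, such as those of J.~Bedrossian, A.~Blumenthal and S.~Punshon-Smith \cite{BBP} and of W.~Cooperman and K.~Rowan \cite{CR}, use noise that is renewed in time. This gives a Markov process, to which the criterion of H.~Furstenberg \cite{Fu} and F.~Ledrappier \cite{Le} applies. The flow in a porous material has no such structure. It is steady and real analytic, and each grain affects it at all distances through the pressure.

We prove that for random arrays of inclusions in $\R^3$ with slightly rough walls, \emph{almost every streamline with nonzero mean velocity has a positive Lyapunov exponent} (Theorem~\ref{main}). Neither diluteness nor weak disorder is assumed. It follows that the permeability is an integral over the chaotic streamlines alone (Corollary~\ref{flux}).

The main tool is a family of \emph{screened deformations}. Changing one grain creates a disturbance that one expects to decay like a Darcy dipole. We adjust the other grains so that it decays exponentially, while the law of the medium stays absolutely continuous. A streamline with zero exponent then has two partners in the deformed medium, one sharing its past and one sharing its future. Comparing them gives a contradiction. This last step is modelled on the invariance principle of F.~Ledrappier \cite{Le} and of A.~Avila and M.~Viana \cite{AV}. We also borrow the moment argument of quantitative homogenization, in the form used by M.~Duerinckx and A.~Gloria \cite{DG}, the induction on scales of J.~Fr\"ohlich and T.~Spencer \cite{FS}, and sprinkling as in \cite{Sz}. Pairs of Stokes flows with orthogonal wall shear, which we must exclude, also arise in the work of Y.~Chitour, D.~Kateb and R.~Long \cite{CKL} on generic simplicity of eigenvalues.

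Section~\ref{defs} defines the medium. Section~\ref{cell} solves the cell problem and estimates its dependence on distant grains. Section~\ref{obs} shows that a Stokes flow can be detected from the walls, with an exponentially small error. The screened deformations are constructed in Section~\ref{screen}, and the main theorem is proved in Section~\ref{dyn}.

\subsection{Definition of the medium, the permeability and the exponent}\label{defs}
Let $Q=[-\frac12,\frac12)^3$ and $Q_k=k+Q$ for $k\in\Z^3$. Let $Q'$ be the concentric open cube at distance $3\delta>0$ from $\partial Q$. Fix a nonempty compact body $G\subset Q'$ with smooth boundary $\Gamma$ and connected complement. It may have several components. Fix a smooth embedding $\Xi:\Gamma\times[-1,1]\to Q'$ with $\Xi(\gamma,0)=\gamma$, such that $\Xi(\gamma,\varrho)\in G$ exactly when $\varrho\le0$. For $h:\Gamma\to(-\frac12,\frac12)$, let $G(h)$ be the body obtained by moving the wall to $\{\Xi(\gamma,h(\gamma))\}$.

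Let $(\mu_i,\varphi_i)$ be the orthonormal eigenpairs of $-\Delta_\Gamma$, and let $\zeta_i$ be independent standard Gaussians. Fix $\sigma>0$, $0<\vartheta<1$ and $\vartheta/2<\alpha<\min(\vartheta,\frac12)$. The Mat\'ern field
\[
\tilde h=\sigma\sum_i(1+\mu_i)^{-1-\vartheta/2}\zeta_i\varphi_i
\]
has Cameron--Martin space $H^{2+\vartheta}(\Gamma)$ and takes values in the closure of $C^\infty(\Gamma)$ in $C^{1,\alpha}(\Gamma)$. In that closure let $\mathcal U=\{\norm h_\infty<\frac12,\ \norm h_{C^{1,\alpha}}<C_*\}$, with any fixed $C_*>0$. Let $h$ have the law of $\tilde h$ conditioned on $\mathcal U$.

Let $F$ be an independent random diffeomorphism of $\R^3$, equal to the identity outside $Q'$. Its law is arbitrary, provided it is carried by a set of diffeomorphisms that is compact in $C^\infty$. The medium is a family $\omega=(F_k,h_k)_{k\in\Z^3}$ of independent copies of $(F,h)$, with law $\PP$ on the product space $\Omega$. Its solid part is
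\[
S=\bigcup_kS_k,\qquad S_k=k+F_k(G(h_k)).
\]
Thus $F_k$ sets the positions, sizes and shapes of the grains in a cell, and $h_k$ their roughness. For $F=\mathrm{id}$ and $C_*$ small, we get an arbitrarily small perturbation of a periodic array of the kind studied in \cite{BOZ}.

The viscosity is set to $1$. A \emph{Stokes flow} in an open set $O$ is a divergence-free field $v\in H^1(O)^3$ that vanishes on $S$ and satisfies $\Delta v=\nabla P$ in $O\setminus S$. If $O$ is unbounded, $H^1_{loc}$ replaces $H^1$. We write $P_k$ for the average of $P(k+\cdot)$ against a fixed smooth probability density supported in the interior of $Q\setminus Q'$.

Fix a unit vector $\be$. The cell problem asks for a $\Z^3$-stationary Stokes flow $u=u(\omega,x)$ in $\R^3$ with
\begin{equation}\label{cp}
\E\int_Q|\nabla u|^2<\infty,\qquad \E(P_k-P_0)=-\be\cdot k .
\end{equation}
With $p=P+\be\cdot x$, this is the usual equation $\Delta u-\nabla p=-\be$. The permeability is defined by $\bK\be=\E\int_Qu$.

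By Theorem~\ref{stat} and Schauder estimates, $u$ is almost surely locally Lipschitz with at most linear growth. So it generates a volume-preserving flow $X_s$. Identify $(\omega,x+k)$ with the shifted medium at the point $x$. Then $X_s$ acts on $\mathcal X=\Omega\times Q$ and preserves $\PP\otimes dx$. By the theorems of Birkhoff and Oseledets, the limits
\[
U=\lim_{s\to\pm\infty}\frac{X_s(x)}s,\qquad
\lambda=\lim_{s\to\pm\infty}\frac1{|s|}\log\norm{DX_s(x)}
\]
exist almost everywhere. The exponent along $u$ is zero by recurrence, and the three exponents sum to zero. Hence they are $\lambda,0,-\lambda$. Our aim is to prove that $U\ne0$ implies $\lambda>0$.

\section{The cell problem in a random medium}\label{cell}
\subsection{Function spaces}
We write $\Lambda_R$ for the set $\{k\in\Z^3:|k|_\infty\le R\}$ and also for the open cube formed by these cells. Distances in $\Z^3$ are taken in $|\cdot|_\infty$. Put
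\[
\br k=1+|k|,\qquad |v|_k=\norm{\nabla v}_{L^2(Q_k)},\qquad
\norm v_\Lambda^2=\sum_{k\in\Lambda}|v|_k^2,\qquad a(v,w)=\int\nabla v:\nabla w .
\]
Let $V$ be the space of divergence-free fields in $H^1(\R^3)^3$ that vanish on $S$. The same letter is used on a torus.

All cell geometries are images of one of them under uniformly $C^{1,\alpha}$ diffeomorphisms. So the following standard facts hold with deterministic constants.
\begin{itemize}
\item If $v$ vanishes on $S_k$, then $\norm v_{L^2(Q_k)}\le C|v|_k$. Hence $a$ is coercive on $V$.
\item A Stokes flow satisfies $\norm{P-P_k}_{L^2(Q_k\setminus S)}\le C|v|_k$. For adjacent cells, $P_k-P_{k'}$ is a deterministic bounded linear functional of $\nabla v$ on $Q_k\cup Q_{k'}$.
\item A Stokes flow is $C^{1,\alpha}$ up to the walls and its pressure is $C^\alpha$, with local estimates in terms of the energy \cite{GM}. In the fluid it is analytic and biharmonic. Thus $v(x)=(\rho_d*v)(x)$ if $\dist(x,S)>d$, where $\rho_d$ is a fixed smooth radial kernel scaled to radius $d$.
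\item Let $\Sigma_k$ be the $\delta$-neighbourhood of $\partial Q_k$. Interior estimates and minimality of the energy give $|v|_k\le C\norm v_{L^2(\Sigma_k)}$ for Stokes flows.
\item For divergence-free $v$ there is a divergence-free $\Pi_kv\in H^1_0(Q_k)^3$, equal to $v$ on $k+Q'$, with $\norm{\Pi_kv}_{H^1}\le C\norm v_{H^1(Q_k)}$. It is obtained by a cutoff and a Bogovskii correction.
\end{itemize}

\begin{lemma}\label{hole}
There is $\beta>0$ with the following properties.
\begin{enumerate}
\item[(a)] A Stokes flow in $\Lambda_{2R}$, $R\ge1$, satisfies $\norm v_{\Lambda_R}\le C\norm v_{\Lambda_{2R}\setminus\Lambda_R}$ and $|v|_0\le CR^{-\beta}\norm v_{\Lambda_R}$.
\item[(b)] On a torus, let $v\in V$ solve $a(v,\cdot)=\ell$, where $\ell$ depends only on values in $\Lambda_r$. Then $\norm v_{\Lambda_R^c}\le C(r/R)^\beta\norm{\nabla v}_{L^2}$ for $R\ge r\ge1$.
\end{enumerate}
\end{lemma}
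\begin{proof}
Test the equation with $\chi^2v$ and use $\norm{\chi v}_{L^2}\le C\norm{\nabla(\chi v)}_{L^2}$. For any constant $c$,
\begin{equation}\label{cacc}
\int|\nabla(\chi v)|^2\le C\int_{S^c}\big(|v|^2+|P-c|^2\big)|\nabla\chi|^2 .
\end{equation}
Let $\chi$ pass from $1$ to $0$, or from $0$ to $1$, across $\Lambda_{2R}\setminus\Lambda_R$. By the discrete Poincar\'e inequality for $(P_k)$ on this annulus, the right side is at most $C\norm v^2_{\Lambda_{2R}\setminus\Lambda_R}$ for a suitable $c$. Filling the hole and iterating over dyadic scales gives the decay.
\end{proof}

\subsection{Stationary solution of the cell problem \eqref{cp}}
Let $\norm\cdot_q$ denote the norm of $L^q(\PP)$.

\begin{theorem}\label{stat}
Problem \eqref{cp} has a unique solution. It is almost surely not identically zero, and $\kappa:=\be\cdot\bK\be>0$. Moreover:
\begin{enumerate}
\item[(i)] $|u|_0$ has finite moments of all orders.
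\item[(ii)] Let $\ell$ be a deterministic linear functional of norm $1$ on $H^1(\Lambda_r)^3$. For large $q$ and $R\ge r\ge1$,
\[
\norm{\ell(u)-\E\ell(u)}_q\le C_qr^{3/q},\qquad
\big\|\ell(u)-\E[\ell(u)\mid\omega|_{\Lambda_R}]\big\|_q\le C_q(r/R)^\beta R^{3/q}.
\]
\item[(iii)] If finitely many cells are resampled, then $u$ almost surely changes by an element of $H^1(\R^3)^3$.
\end{enumerate}
\end{theorem}
\begin{proof}
Extend $\omega|_{\Lambda_L}$ periodically, and let $u$ for now be the periodic solution. Put $N=\norm{\,|u|_0\,}_q<\infty$.

\emph{Step 1: sensitivity.} Let $u^{(k)}$ be the solution after resampling cell $k$, and let $w=u-u^{(k)}$. Then $a(w,\cdot)$ vanishes on the fields admissible for both media. One such field is $w-\Pi_kw$, so $a(w,w)=a(w,\Pi_kw)$ and
\begin{equation}\label{resample}
\norm{\nabla w}_{L^2}\le C(|u|_k+|u^{(k)}|_k).
\end{equation}
Let $v\in V$ solve $a(v,\cdot)=\ell$ in the original medium. Since $v-\Pi_kv$ is admissible for both media,
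\[
\ell(w)=\ell(\Pi_kw)+a(\Pi_kv,w)-a(v,\Pi_kw).
\]
Thus $|\ell(w)|\le Cc_k(|u|_k+|u^{(k)}|_k)$. Here $c_k$ is $|v|_k$ plus, for $k\in\Lambda_r$, the $H^1(Q_k)$ norm of the Riesz representative of $\ell$. We have $\sum c_k^2\le C$, and Lemma~\ref{hole}(b) gives $\sum_{k\notin\Lambda_R}c_k^2\le C(r/R)^{2\beta}$.

We use the moment form of the Efron--Stein inequality \cite[Theorem~2]{BBLM}. For a function $Y$ of independent variables and $q\ge2$,
\[
\norm{Y-\E Y}_q\le C_q\Big\|\Big(\sum_k\E\big[|Y-Y^{(k)}|^2\,\big|\,\omega\big]\Big)^{1/2}\Big\|_q .
\]
Split the sum into dyadic shells. The maximum over $k\in\Lambda_R$ of $\E[(|u|_k+|u^{(k)}|_k)^2\mid\omega]^{1/2}$ has $L^q$ norm at most $CR^{3/q}N$. If $3/q<\beta$, summing the shells gives the first bound of (ii) with an extra factor $N$. Applying the inequality conditionally on $\omega|_{\Lambda_R}$ gives the second, with the same factor.

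\emph{Step 2: moments.} Let $P^r$ be the moving average of $(P_k)$ over $\Lambda_r$, where $r\le R$. Then
\[
\norm{P-P^r}_{\ell^2(\Lambda_{2R})}\le Cr\norm u_{\Lambda_{3R}}.
\]
An increment of $P^r$ has mean at most $1$ in modulus, and it is a functional of $u$ of norm at most $Cr^{-3/2}$. By Step~1, its $L^q$ norm is at most $1+Cr^{-3/2+3/q}N$. Let $N_R$ be the $L^q$ norm of $\norm u_{\Lambda_R}$. By \eqref{cacc}, the discrete Poincar\'e inequality for $P^r$, and stationarity,
\[
N_R\le C\frac rRN_R+CR^{3/2}\big(1+r^{-3/2+3/q}N\big).
\]
Take $r$ to be a small fixed fraction of $R$. Lemma~\ref{hole}(a) then gives
\[
N\le CR^{-\beta}N_R\le CR^{3/2}+CR^{3/q-\beta}N .
\]
For a large fixed $R$, this bounds $N$ uniformly for large $L$.

\emph{Step 3: the limit.} Take a weak limit along a sequence $L\to\infty$. The equations, \eqref{cp}, (i), (ii) and \eqref{resample} pass to the limit, and \eqref{resample} gives (iii). Periodizing $\omega|_{\Lambda_L}$ or $\omega|_{k+\Lambda_L}$ leads to the same conditional expectations given a fixed finite box. So (ii) shows that the limit is stationary.

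If a stationary Stokes flow has pressure increments of mean zero, the mean ergodic theorem gives $\E|P_k-P_0|^2=o(|k|^2)$. Then \eqref{cacc} gives $\E\norm v^2_{\Lambda_R}=o(R^3)$, which proves uniqueness. The same sublinearity holds for $p$. Testing with $\chi u$ for a wide cutoff $\chi$ therefore gives $\kappa=\E\int_Q|\nabla u|^2$. This is positive because $P$ is not constant. By ergodicity, $u\not\equiv0$ almost surely.
\end{proof}

\section{Observation of a Stokes flow from the walls}\label{obs}
\subsection{Shear on a rough wall}
Let $\mathcal S_0$ be the set of functions $\psi$ on $\R^2$ with $\hat\psi\in C_c^\infty(\R^2\setminus\{0\})$, and put $\psi_r=r^{-2}\psi(\cdot/r)$. For $f$ defined near $0$, let $\br{f,\psi_r}=\int\chi f\psi_r$, where the cutoff $\chi$ equals $1$ near $0$. As $r\to0$, changing $\chi$ or adding a polynomial to $f$ changes this by $O(r^\infty)$.

Call $f$ \emph{rough at $0$} if every nonempty open set contains the support of $\hat\psi$ for some $\psi\in\mathcal S_0$ such that $\br{f,\psi_r}$ is not $O(r^{1+2\alpha})$. A wall is rough at a point if the function describing it as a graph over its tangent plane is rough there.

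\begin{lemma}\label{rough}
Almost surely, every wall is rough at a dense set of points.
\end{lemma}
\begin{proof}
Fix a point of $\Gamma$, a chart centred there, and $\psi\ne0$. Choose a real $\phi\in C_c^\infty$ with $\int\phi\psi\ne0$. The function $\phi(\cdot/r)$ has Cameron--Martin norm $O(r^{-1-\vartheta})$, and its pairing with $\psi_r$ is a nonzero constant. So the real or the imaginary part of $\br{\tilde h,\psi_r}$ is Gaussian with standard deviation at least $cr^{1+\vartheta}$. Since $\vartheta<2\alpha$, it is almost surely not $O(r^{1+2\alpha})$. Using countably many points and functions $\psi$, we find that $h$ is rough at a dense set of points.

At such a point let $h_*$ be $h$ minus its affine part. Then $h_*=O(|y|^{1+\alpha})$ and $\nabla h_*=O(|y|^\alpha)$. Expanding the smooth map $F\circ\Xi$ shows that the wall is the graph of $c\,h_*(Ly)+O(|y|^{1+2\alpha})$, with $c\neq0$ and $L$ an invertible matrix. This function is rough at $0$.
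\end{proof}

In the next lemma the fluid near $0$ is $\{x_3>\eta(x_1,x_2)\}$, where $\eta\in C^{1,\alpha}$, $\eta(0)=0$ and $\nabla\eta(0)=0$. For a Stokes flow $v$ put $\tau_v(y)=\partial_3v(y,\eta(y))$. The vector $\tau_v(0)$ is horizontal, because $\dv v=0$.

\begin{lemma}\label{shear}
Let $v$ be a Stokes flow near $0$, let $\mathbf a=\tau_v(0)$, and let $\mathbf b$ be horizontal. For $\psi\in\mathcal S_0$,
\[
\br{\mathbf b\cdot\tau_v,\psi_r}=r^{-1}\br{\eta,(M(D)\psi)_r}+O(r^{2\alpha}),\qquad
M(\xi)=|\xi|\,\mathbf a\cdot\mathbf b+\frac{(\mathbf a\cdot\xi)(\mathbf b\cdot\xi)}{|\xi|}.
\]
\end{lemma}
\begin{proof}
Compose $v-\mathbf ax_3$ and $P-P(0)$ with $y=(y',y_3)\mapsto(y',y_3+\eta(y'))$, and call the results $w$ and $\pi$. Then $w=-\mathbf a\eta$ on $y_3=0$, and $|\nabla w|+|\pi|+|\nabla\eta|=O(|y|^\alpha)$. Hence, for $y_3>0$,
\[
\dv(\nabla w-\pi I+E)=0,\qquad \dv w=E_0,
\]
where $E$ and $E_0$ are continuous and $O(|y|^{2\alpha})$.

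Define a Stokes solution $(v^*,P^*)$ in the half space, with boundary value $\mathbf b\psi_r$, by
\[
\hat v^*=\Big(\mathbf b-y_3\frac{\xi(\xi\cdot\mathbf b)}{|\xi|},\ -iy_3\,\xi\cdot\mathbf b\Big)e^{-|\xi|y_3}\hat\psi_r,\qquad
\hat P^*=-2i(\xi\cdot\mathbf b)e^{-|\xi|y_3}\hat\psi_r .
\]
These are rescaled rapidly decreasing functions. So
\[
\int_{y_3>0}|y|^{2\alpha}(|\nabla v^*|+|P^*|)+\int_{y_3=0}|y|^{2\alpha}|v^*|=O(r^{2\alpha}),
\]
and terms containing derivatives of a cutoff are $O(r^\infty)$. Both $w$ and $v^*$ are horizontal on $y_3=0$. Green's formula therefore gives
\[
\int_{y_3=0}\chi\,\partial_3w\cdot v^*=\int_{y_3=0}\chi\,w\cdot\partial_3v^*+O(r^{2\alpha}).
\]
On this plane $\partial_3w=\tau_v-\mathbf a$ and $-\mathbf a\cdot\partial_3v^*=M(D)\psi_r$, which proves the claim.
\end{proof}

\begin{theorem}\label{uc}
Let $v,v'$ be Stokes flows in an open set $O$ such that $O\setminus S$ is connected. Suppose that $\nabla v:\nabla v'=0$ on a nonempty open piece of wall in $O$ in which rough points are dense. Then $v\equiv0$ or $v'\equiv0$.
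\end{theorem}
\begin{proof}
Take coordinates at a rough point, and put $\mathbf a=\tau_v(0)$ and $\mathbf b=\tau_{v'}(0)$. The hypothesis says that $\tau_v\cdot\tau_{v'}=0$. Hence $\mathbf a\cdot\mathbf b=0$ and $\mathbf b\cdot\tau_v+\mathbf a\cdot\tau_{v'}=O(|y|^{2\alpha})$. Since $M$ is symmetric in $\mathbf a,\mathbf b$, Lemma~\ref{shear} gives $\br{\eta,(M(D)\psi)_r}=O(r^{1+2\alpha})$ for all $\psi\in\mathcal S_0$. If $\mathbf a$ and $\mathbf b$ were both nonzero, $M$ would be nonzero on an open set, contradicting roughness. By continuity, $|\nabla v||\nabla v'|=0$ on the piece of wall. So we may assume that $\nabla v=0$ on a smaller open piece.

We claim that $\partial_jv\in H^1$ near this piece. There is $\theta\in(0,1)$ such that
\[
\sup_{B_{\theta r}(x)}|\nabla v|\le\theta^{3/4}\sup_{B_r(x)}|\nabla v|
\]
for small $r$, locally uniformly for $x$ in the piece. Otherwise, rescaling and Schauder estimates would produce a flow over a flat wall whose gradient vanishes at $0$, is at most $1$ in $B_1$, and has supremum at least $\theta^{3/4}$ in $B_\theta$. Such a flow is smooth up to the wall, so this is impossible for small $\theta$. It follows that $|\nabla v|\le C\dist(\cdot,S)^{3/4}$ and $|\nabla^2v|\le C\dist(\cdot,S)^{-1/4}$, which proves the claim.

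Thus each $\partial_jv$ is a Stokes flow, and $v$ is $C^{2,\alpha}$ up to the wall. Take coordinates at a rough point again. For $j=1,2$ we have $\tau_{\partial_jv}=-\partial_j\eta\,\tau_{\partial_3v}$. Put $\mathbf c=\tau_{\partial_3v}(0)$. Lemma~\ref{shear} for $\partial_1v$, with $\mathbf a=0$ and $\mathbf b=\mathbf c$, gives $|\mathbf c|^2\br{\partial_1\eta,\psi_r}=O(r^{2\alpha})$. Roughness forces $\mathbf c=0$.

So $\nabla^2v$ vanishes on the piece, and so does $\nabla P=\Delta v$. Extend $v$ by zero and $P$ by a constant across the wall. The extension solves the Stokes system in a full ball. By analyticity, $v\equiv0$.
\end{proof}

\subsection{Deformation of the walls}
Let $\HH$ be the Hilbert space of families $z=(z_k)$ with
\[
\norm z^2_\HH=\sum_k\br k^8\norm{z_k}^2_{H^5(\Gamma)}<\infty,
\]
and write $\omega+z=(F_k,h_k+z_k)$. Call $\omega$ \emph{$A$-tame} if $|u|_k\le A\br k$ and $\dist(h_k,\partial\mathcal U)\ge\br k^{-4}/A$ for all $k$. The function $r\mapsto\PP(\tilde h\in r\mathcal U)$ is positive and log-concave \cite{Bo}, hence locally Lipschitz. So $\PP(\dist(h,\partial\mathcal U)<\epsilon)\le C\epsilon$. With Theorem~\ref{stat}(i) and the Borel--Cantelli lemma, this shows that almost every $\omega$ is $A$-tame for some $A$.

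Let $\varpi_k>0$ be the normal component of $\partial_\varrho(F_k\circ\Xi)$ on $\partial S_k$. For $\varphi$ on $\Gamma$, viewed as a function on $\partial S_k$, define
\[
B_k(u,v)\varphi=\int_{\partial S_k}(\nabla u:\nabla v)\,\varphi\,\varpi_k\,dS,\qquad
b_k^m(u,v)=\max_{i\le m}|B_k(u,v)\varphi_i| .
\]

\begin{lemma}\label{deform}
Let $\omega$ be $A$-tame. For $\norm z_\HH<\rho(A)$ we have $\omega+z\in\Omega$, and there is a unique Stokes flow $u^z$ in this medium with $u^z-u\in H^1(\R^3)^3$. Moreover:
\begin{enumerate}
\item[(a)] The map $z\mapsto u^z-u$ is $C^1$ into $L^2$, with bounded derivative $y\mapsto\dot u[y]$.
\item[(b)] At distance at least $d\in(0,1)$ from the walls, $u^z(x)$ is smooth in $(z,x)$. Its derivatives of order $l$ are bounded by $C_{l,A}\br x d^{-C_l}$.
\item[(c)] Let $f$ be a distribution compactly supported in the fluid, and let $v$ be the flow driven by the force $f$, with finite energy away from its support. For finitely supported $y$,
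\begin{equation}\label{had}
f(\dot u[y])=-\sum_kB_k(u^z,v)y_k .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. In the collar coordinates of cell $k$ define $T_z(\gamma,\varrho)=(\gamma,\varrho+\chi(\varrho)z_k(\gamma))$, and let $T_z$ be the identity elsewhere. This map carries the solid of $\omega$ to that of $\omega+z$. The Piola transform
\[
(T_z)_*v=\big(DT_z\,v/\det DT_z\big)\circ T_z^{-1}
\]
preserves incompressibility. The form $a_z(v,w)=a((T_z)_*v,(T_z)_*w)$ is smooth in $z$. On $Q_k$ it differs from $a$ by $O(\norm{z_k}_{H^5})$.

Writing $u^z=(T_z)_*(u+w(z))$, we must solve
\[
a_z(w(z),\cdot)=(a-a_z)(u,\cdot)\quad\text{on }V .
\]
By tameness, the right side has norm at most $CA\norm z_\HH$. The Lax--Milgram lemma gives a unique $w(z)\in V$, smooth in $z$ with bounded derivatives of all orders. Uniqueness of $u^z$ follows from Lemma~\ref{hole}(a). This proves (a). For (b), change variables by $T_z$ in $u^z=\rho_d*u^z$.

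Formula \eqref{had} is Hadamard's. By Green's formula, $f(u^{z+\epsilon y}-u^z)$ is a difference of two wall integrals. One pairs the traction of $u^{z+\epsilon y}$ with $v$ where the wall has advanced. The other pairs the traction of $v$ with $u^{z+\epsilon y}$ where it has receded. Divide by $\epsilon$ and use the uniform $C^{1,\alpha}$ bounds. The pressures drop out in the limit, since the normal derivative of a Stokes flow is tangent to the wall.
\end{proof}

\subsection{Observation at large scales}
\begin{lemma}\label{base}
Fix $L,M\ge1$. Almost every configuration in $\Lambda_L$ has a neighbourhood on which the following holds for some integer $m$. Let $u,v$ be any Stokes flows in $\Lambda_L$ with $\max_{\Lambda_L}|u|_k\le M$ and $|\Lambda_L|^{-1}\int_{\Lambda_L}u\cdot\be\ge\kappa/4$. Then
\begin{equation}\label{baseineq}
|v|_0\le e^{-L}\max_{\Lambda_L}|v|_k+m\,b_0^m(u,v).
\end{equation}
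\end{lemma}
\begin{proof}
Take a configuration as in Lemma~\ref{rough}. If the claim fails, there are configurations converging to it and flows $u_m,v_m$ violating \eqref{baseineq}, with $\max|v_m|_k=1$. A subsequence converges weakly in $H^1$ to Stokes flows $u,v$. By Schauder estimates the gradients converge uniformly on the fluid part of $Q_0$, up to the wall, after the domains are identified. Hence $u\not\equiv0$, $|v|_0\ge e^{-L}$, and $B_0(u,v)\varphi_i=0$ for all $i$. This contradicts Theorem~\ref{uc}.
\end{proof}

The hypotheses of this lemma may fail in arbitrarily large regions of the medium. An induction on scales shows that these regions do no harm.

\begin{theorem}\label{large}
There are constants $m,C$ such that almost all of $\Omega$ is covered by countably many measurable sets $\Omega_*$ of the following kind. There are $A,\rho,n_0$ such that each $\omega\in\Omega_*$ is $A$-tame and
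\begin{equation}\label{obsineq}
\norm v_{\Lambda_{n^2}}\le Cn^7\Big(e^{-n/4}\norm v_{\Lambda_{(n+1)^2}}+\max_{k\in\Lambda_{(n+1)^2}}b_k^m(u^z,v)\Big)
\end{equation}
whenever $n\ge n_0$, $\norm z_\HH<\rho$, and $v$ is a Stokes flow in $\Lambda_{(n+1)^2}$ for the medium $\omega+z$.
\end{theorem}
\begin{proof}
Let $L_0$ be large and $L_{j+1}=\lfloor L_j^{3/2}\rfloor$.

\emph{Step 1: defects.} Put $Y_k=(Y^1_k,Y^2_k)=(\kappa^{-1}\int_{Q_k}u\cdot\be,\ \norm u_{L^2(\Sigma_k)})$. Apply Theorem~\ref{stat}(ii) to $Y^1_k$ and to the values $u(x)$, $x\in\Sigma_k$. This gives stationary approximations $Y^R_k$, depending only on $\omega|_{k+\Lambda_R}$, with
\begin{equation}\label{loc}
\PP\big(|Y_k-Y_k^R|>R^{-\beta/2}\big)=O(R^{-\infty}).
\end{equation}

Choose $M$ so that $Y^2_k\le L_0+1$ implies $|u|_k\le M/2$. By Lemma~\ref{base}, there are $m$ and an open set $\mathcal G$ of configurations in $\Lambda_{L_0}$, of probability at least $1-L_0^{-21}$, such that the conclusion of that lemma holds within distance $1/m$ of $\mathcal G$.

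Let $D_0(Y,t)$ be the set of sites $k$ for which, on $k+\Lambda_{L_0}$, at least one of the following occurs: the average of $Y^1$ is below $1-t$; the maximum of $Y^2$ exceeds $L_0+t$; the configuration is not in $\mathcal G$. Let $D_{j+1}(Y,t)$ be the set of $k$ such that $k+\Lambda_{L_{j+1}}$ contains two sites of $D_j(Y,t)$ more than $10L_j$ apart.

Put $t_0=\frac14$ and $t_{j+1}=t_j+2L_j^{-\beta/2}\le\frac12$. Let $p_j=\PP(0\in D_j(Y,t_j))$. Theorem~\ref{stat} gives $p_0\le L_0^{-20}$. By \eqref{loc}, outside an event of probability $L_j^{-40}$ we have, within $\Lambda_{L_{j+1}}$,
\[
D_j(Y,t_{j+1})\subset D_j\big(Y^{L_j},t_j+L_j^{-\beta/2}\big)\subset D_j(Y,t_j).
\]
Membership of $k$ in the middle set depends only on $\omega|_{k+\Lambda_{3L_j}}$. By independence,
\[
p_{j+1}\le(3L_{j+1})^6(p_j+L_j^{-40})^2+L_j^{-40}.
\]
By induction $p_j\le L_j^{-20}$. Set $D_j=D_j(Y,\frac12)$, so that $\PP(k\in D_j)\le L_j^{-20}$.

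\emph{Step 2: induction.} Let $\omega$ be $A$-tame and $\norm z_\HH<\rho$. Write $b_i=b^m_i(u^z,v)$. We claim that for $k\notin D_j$ and every Stokes flow $v$ in $k+\Lambda_{L_j}$,
\begin{equation}\label{ind}
|v|_k\le e^{-c_jL_j}\max_{k+\Lambda_{L_j}}|v|_i+mL_j^4\max_{k+\Lambda_{L_j}}b_i .
\end{equation}
Here $c_0=1$ and $c_{j+1}=c_j(1-100L_j/L_{j+1})\ge\frac12$. For $j=0$ this is \eqref{baseineq}. Indeed, for small $\rho$ the medium $\omega+z$ and the flow $u^z$ meet its hypotheses at every $k\notin D_0$.

Assume \eqref{ind} at level $j$, and let $k\notin D_{j+1}$. Let $b$ be the maximum of $b_i$ over $k+\Lambda_{L_{j+1}}$. The sites of $D_j$ in this box lie in a single box $k_0+\Lambda_{10L_j}$. Consider a site $i\in k+\Lambda_{L_{j+1}-40L_j}$.
\begin{itemize}
\item If $i\notin D_j$, then $|v|_i\le e^{-c_jL_j}|v|_{i'}+mL_j^4b$ for some $i'$ within $L_j$ of $i$.
\item If $i\in D_j$, apply Lemma~\ref{hole}(a) to the annulus $k_0+(\Lambda_{20L_j}\setminus\Lambda_{10L_j})$, and then \eqref{ind} at its sites. This gives $|v|_i\le\frac12|v|_{i'}+CmL_j^{11/2}b$ for some $i'\in k_0+\Lambda_{21L_j}$.
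\end{itemize}
Iterate $i\mapsto i'$ from $k$. The terms containing $b$ sum to at most $2CmL_j^{11/2}b\le mL_{j+1}^4b$. If the path never leaves $k+\Lambda_{L_{j+1}-40L_j}$, the other term tends to zero. If it leaves, it has made at least $L_{j+1}/L_j-100$ steps of the first kind, because all steps of the second kind begin and end in $k_0+\Lambda_{21L_j}$. This proves \eqref{ind} at level $j+1$.

\emph{Step 3.} Given a large $n$, take the largest $j$ with $L_j\le n$. Then $L_j\ge n^{2/3}$. The probability that $D_j$ meets $\Lambda_{(n+1)^2}$ is $O(n^{6-40/3})$, which is summable. So almost surely this does not happen for $n\ge n_0(\omega)$. Starting from any $k\in\Lambda_{n^2}$, we can then iterate \eqref{ind} $\lfloor n/L_j\rfloor$ times and gain a factor $e^{-n/4}$. Summing the squares over $k$ gives \eqref{obsineq}. The sets $\Omega_*$ are obtained by fixing integers $A$ and $n_0$.
\end{proof}

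\section{Construction of screened deformations}\label{screen}
Fix one of the sets $\Omega_*$, and work in the medium $\omega+z$ with $\omega\in\Omega_*$ and $\norm z_\HH<\rho$.

Let $\tr_n$ denote the trace on $\partial\Lambda_{n^2}$. Let $\mathcal Y_n$ be the space of traces of divergence-free fields in $H^1(\R^3)^3$, with the quotient Hilbert norm. This space does not depend on the medium. Rescaling a divergence-free extension operator for the unit cube gives
\[
\norm{\tr_nv}\le Cn^2\norm v_{\Lambda_{n^2}},\qquad v\in V.
\]
For $g\in\mathcal Y_n$, let $E_ng\in V$ be the extension of least energy. Applying $I-\sum_k\Pi_k$ to any extension shows that $\norm{E_n}\le C$.

Let $\mathcal Z_n\subset\HH$ be spanned by $\varphi_1,\dots,\varphi_m$ in the cells of $\Lambda_{(n+1)^2}$, with these functions as an orthonormal basis. Define
\[
\mathcal R_n=\tr_{n+1}E_n:\mathcal Y_n\to\mathcal Y_{n+1},\qquad
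J_n=\tr_{n+1}\dot u[\cdot]:\mathcal Z_n\to\mathcal Y_{n+1},\qquad
\mathcal A_n=J_nJ_n^*+e^{-n/2}.
\]
Thus $\mathcal R_n$ carries a disturbance outward by one shell, and $J_n$ gives the effect there of a change of the walls. Given $g_{n_0}\in\mathcal Y_{n_0}$, cancel the disturbance shell by shell:
\begin{equation}\label{iter}
y_n=-J_n^*\mathcal A_n^{-1}\mathcal R_ng_n,\qquad
g_{n+1}=\mathcal R_ng_n+J_ny_n=e^{-n/2}\mathcal A_n^{-1}\mathcal R_ng_n .
\end{equation}

\begin{lemma}\label{decay}
The linear maps $g_{n_0}\mapsto g_n$ and $g_{n_0}\mapsto y_n\in\HH$, and their derivatives of each order in $z$, have norm $O(e^{-n^2/10})$. Moreover, for $n\ge n_0$,
\begin{equation}\label{tail}
\Big\|E_{n_0}g_{n_0}+\dot u\Big[\sum_iy_i\Big]\Big\|_{L^2(\R^3\setminus\Lambda_{n^2})}\le Ce^{-n^2/10}\norm{g_{n_0}} .
\end{equation}
The bounds are uniform in $\omega\in\Omega_*$ and $z$.
\end{lemma}
\begin{proof}
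For $f\in\mathcal Y_{n+1}$, let $v\in V$ solve $a(v,\cdot)=(f,\tr_{n+1}\cdot)$. Then $v$ is a Stokes flow in $\Lambda_{(n+1)^2}$, and $\norm{\nabla v}_{L^2}\le C\norm f$. By \eqref{had}, the coordinates of $J_n^*f$ are the numbers $-B_k(u^z,v)\varphi_i$. Also,
\[
(f,\mathcal R_ng)=a(v,E_ng)=a(E_n\tr_nv,E_ng)\le Cn^2\norm v_{\Lambda_{n^2}}\norm g .
\]
Theorem~\ref{large} now gives
\[
\norm{\mathcal R_n^*f}\le Cn^9\big(e^{-n/4}\norm f+\norm{J_n^*f}\big).
\]
Hence $\norm{\mathcal A_n^{-1/2}\mathcal R_n}\le Cn^9$. It follows that
\[
\norm{y_n}_{\mathcal Z_n}\le Cn^9\norm{g_n},\qquad \norm{g_{n+1}}\le Cn^9e^{-n/4}\norm{g_n}.
\]
So the map $g_{n_0}\mapsto g_n$ has norm at most $e^{-n^2/8+O(n\log n)}$.

The map $T_z$ is the identity near the faces of the cells. Therefore each $z$-derivative of $\mathcal R_n$ and $J_n$ is bounded by a power of $n$, and each $z$-derivative of $\mathcal A_n^{-1}$ by $e^{O(n)}$. A derivative of order $l$ falls on at most $l$ factors of the product. So it obeys the same bound $e^{-n^2/8+O(n\log n)}$.

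Finally, by induction on $n$, the field $E_{n_0}g_{n_0}+\dot u[\sum_{i<n}y_i]$ equals $E_ng_n$ outside $\Lambda_{n^2}$. Indeed, both are exterior Stokes flows of finite energy with trace $g_n$. The remaining terms are estimated by Lemma~\ref{deform}(a).
\end{proof}

For a smooth function $\varphi$ on $\Gamma$, regarded as a deformation of cell $0$, start \eqref{iter} from $g_{n_0}=\tr_{n_0}\dot u[\varphi]$ and put
\[
W(z)\varphi=\varphi+\sum_{n\ge n_0}y_n .
\]
Outside $\Lambda_{n_0^2}$, the field $\dot u[W(z)\varphi]$ is the one estimated in \eqref{tail}.

Choose six eigenfunctions $\varphi_{i_1},\dots,\varphi_{i_6}$. For small $t\in\R^6$, let $z(t)$ be the image of $0$ under the time-one flow of the vector field $z\mapsto W(z)\sum_lt_l\varphi_{i_l}$. Put $\omega_t=\omega+z(t)$ and $u^t=u^{z(t)}$.

\begin{theorem}\label{screened}
For $t$ in a fixed neighbourhood of $0$, the following hold uniformly on $\Omega_*$.
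\begin{enumerate}
\item[(i)] The map $t\mapsto z(t)$ is smooth with bounded derivatives, and $\partial_{t_l}z(0)=W(0)\varphi_{i_l}$. With an absolute constant $c>0$,
\[
\norm{z_k(t)}_{H^5}+\norm{u^t-u}_{L^2(Q_k)}\le C|t|e^{-c|k|}.
\]
\item[(ii)] $\PP(\omega\in\Omega_*,\ \omega_t\in\mathcal E)\le C\,\PP(\mathcal E)$ for every Borel set $\mathcal E\subset\Omega$.
\item[(iii)] For each $t$, we have $u^t=u(\omega_t,\cdot)$ almost surely on $\Omega_*$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (i) follows by integrating Lemma~\ref{decay} along the flow.

For (ii), truncate the series for $W$ at $n=N$, and let $\omega^N_t$ be the resulting medium. Only finitely many of the coordinates $\int_\Gamma h_k\varphi_i$ move. Condition on all other coordinates and on the $F_k$. On the resulting finite-dimensional fibre, the law is a product Gaussian restricted to an open set.

Compare with an independent resampling of the cells involved. By Theorem~\ref{stat}(iii), the flows $u$ at almost all points of almost every fibre differ from one another by elements of $H^1$. By the uniqueness in Lemma~\ref{deform}, the vector fields constructed around these points agree where their domains overlap. So $\omega\mapsto\omega^N_t$ is the time-one map of a single smooth vector field on an open subset of the fibre. In particular it is injective.

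The derivative of the $n$-th term of this field has rank $O(n^6)$ and norm $O(e^{-n^2/10})$. Hence the divergence is bounded independently of $N$, and by Liouville's formula the Jacobian is bounded below. The moving coordinates are bounded, their variances take values in a fixed finite set, and their total displacement is bounded in $\ell^1$. So the Gaussian density changes by a bounded factor. The change of variables formula proves (ii) for $\omega_t^N$, uniformly in $N$.

As $N\to\infty$, the truncated flows converge in $\HH$. Fatou's lemma gives (ii) for open $\mathcal E$, and outer regularity gives it for Borel $\mathcal E$.

Part (iii) holds for $\omega^N_t$ by the preceding discussion of the fibres. By Lusin's theorem and the uniform bound (ii), $u(\omega^N_t)\to u(\omega_t)$ in probability in $L^2_{loc}$. By Lemma~\ref{deform}(a), the same sequence converges to $u^t$.
\end{proof}

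\section{Positivity of the Lyapunov exponent}\label{dyn}
\subsection{Streamlines with zero exponent}
Let $\TT$ be the time-one map on $\mathcal X$, and let $Z=\{u\ne0,\ \lambda=0\}$. Give $\mathcal X$ a product metric.

A \emph{forward coupling} is a measurable map $\xi\mapsto\xi'$ from a subset of $Z$ to $\mathcal X$, together with measurable invertible matrices $H(\xi)$. We require that preimages of null sets be null and that, almost everywhere, $Hu(\xi)=u(\xi')$ and
\begin{equation}\label{coup}
\dist(\TT^n\xi,\TT^n\xi')\to0,\qquad C_n:=DX_n(\xi')\,H\,DX_n(\xi)^{-1}\to I
\end{equation}
as $n\to+\infty$. A \emph{backward coupling} is defined in the same way with $n\to-\infty$. In either case $\xi'\in Z$ almost everywhere.

The planes containing $u(\xi)$ form a projective line, namely that of $\R^3/\R u(\xi)$. The next lemma is a version of the invariance principle of \cite{Le,AV} that needs no product structure.

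\begin{lemma}\label{inv}
There is a measurable family of probability measures $\nu(\xi)$, $\xi\in Z$, on these projective lines such that $\nu(\xi')=H_*\nu(\xi)$ almost everywhere, for every forward and every backward coupling.
\end{lemma}
\begin{proof}
Let $\mathsf A^i$ be the cocycle induced by $DX_i$ on the planes $\R^3/\R u$, scaled to preserve area. It grows subexponentially on $Z$.

\emph{Step 1.} Let $\mathrm{Leb}$ denote normalized angular measure, and put
\[
\nu_n^\pm=\frac1n\sum_{i=0}^{n-1}(\mathsf A^{\pm i})^{-1}_*\mathrm{Leb}.
\]
Let $\nu^\pm$ be weak-$*$ limit points, tested against integrable families of continuous functions. Both are invariant under the cocycle. For a forward coupling, \eqref{coup} shows that $\nu^+_n(\xi')-H_*\nu^+_n(\xi)\to0$ in total variation. Weak-$*$ convergence survives composition with $\xi\mapsto\xi'$, because the image measure is absolutely continuous. Hence $\nu^+(\xi')=H_*\nu^+(\xi)$. Likewise $\nu^-$ is preserved by backward couplings.

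Put $\nu=\frac12(\nu^++\nu^-)$ and $Z'=\{\nu^+\ne\nu^-\}$. Birkhoff averages of bounded uniformly continuous functions agree at $\xi$ and $\xi'$. By density, every invariant function agrees at $\xi$ and $\xi'$ almost everywhere. So $\xi\in Z'$ if and only if $\xi'\in Z'$, and the lemma holds off $Z'$.

\emph{Step 2.} On $Z'$ the measure $\nu$ is not a point mass. Consider triples $(\xi,v_1,v_2)$, where $v_1\ne v_2$ are directions weighted by $\nu(\xi)\otimes\nu(\xi)$. This is a finite invariant measure, and it charges almost every fibre over $Z'$. For unit $v_1$, the additive cocycle $\log|\mathsf A^iv_1|$ is integrable and $o(i)$. Atkinson's theorem \cite{At} states that such a cocycle is recurrent. That is, the skew product which adds it to a real variable $r$ is conservative, with Lebesgue measure in $r$.

For $\epsilon>0$ let $\mathcal B_\epsilon=\{|r|\le1,\ \sin\angle(v_1,v_2)\ge\epsilon\}$. Almost every point of $\mathcal B_\epsilon$ returns to it infinitely often. At the return times $\mathsf A^i$ is bounded, because $|\mathsf A^iv_1|\in[e^{-2},e^2]$ and area is preserved. Conversely, starting from $\mathcal B_\epsilon$, the bound $\norm{\mathsf A^i}\le C$ implies $|r|\le1+\log C$ at time $i$.

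By Lusin's theorem, choose increasing compact sets $\mathcal K_l$, exhausting almost all of $Z'$, on which $\nu$ is continuous. Apply Hopf's ratio ergodic theorem to the indicators of $\{|r|\le1+\log C,\ \xi\notin\mathcal K_l\}$ and of $\mathcal B_\epsilon$. It follows that almost every $\xi\in Z'$ has a constant $C_0$ such that $\norm{\mathsf A^i}\le C_0$ infinitely often and, for every $C$,
\begin{equation}\label{ratio}
\lim_{l\to\infty}\limsup_{n\to\infty}
\frac{\#\{0\le i\le n:\norm{\mathsf A^i}\le C,\ \TT^i\xi\notin\mathcal K_l\}}{\#\{0\le i\le n:\norm{\mathsf A^i}\le C_0\}}=0 .
\end{equation}

\emph{Step 3.} For a forward coupling, almost every pair $\xi,\xi'\in Z'$ has this property at both points. The norms of $\mathsf A^i(\xi)$ and $\mathsf A^i(\xi')$ are comparable. So for large $C$ the set $\{i:\norm{\mathsf A^i(\xi)}\le C\}$ contains the sets counted in both denominators. By \eqref{ratio}, for large $l$ it contains infinitely many $i$ with $\TT^i\xi$ and $\TT^i\xi'$ both in $\mathcal K_l$.

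Along these times $\nu(\TT^i\xi')-\nu(\TT^i\xi)\to0$ weakly, as measures on the set of planes in $\R^3$. By invariance and \eqref{coup},
\[
\mathsf A^i(\xi)_*\big(H^{-1}_*\nu(\xi')-\nu(\xi)\big)\to0 .
\]
The maps $\mathsf A^i(\xi)$ and their inverses are bounded at these times. Hence $\nu(\xi')=H_*\nu(\xi)$. Backward couplings are treated by reversing time.
\end{proof}

\subsection{Comparison with the deformed medium}
Let $c_0,A_1>0$, and let $\epsilon>0$ be small in terms of $c_0$. Let $\mathcal P\subset Z\cap(\Omega_*\times Q)$ be a measurable set on which, for all $s\in\R$,
\begin{equation}\label{block}
\norm{DX_s^{\pm1}}+|u(X_s)|^{-1}\le A_1e^{\epsilon|s|},\qquad
c_0|s|-A_1\le|X_s|\le A_1(1+|s|).
\end{equation}
Write $\mathcal P_\omega=\{x:(\omega,x)\in\mathcal P\}$ and $X_s^*w=(DX_s)^{-1}w\circ X_s$. Integrals of $X_s^*w$ over unbounded intervals are understood as $1$-jets at a point of $\mathcal P_\omega$.

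\begin{lemma}\label{holo}
For each $\omega\in\Omega_*$ and small $t$ there are diffeomorphisms $\Phi^\pm_t$ of $\R^3$, of class $C^2$ in $(t,x)$, with $\Phi_0^\pm=\mathrm{id}$ and the following properties. The map $(\omega,x)\mapsto(\omega_t,\Phi^\pm_t(x))$, with $H=D\Phi_t^\pm(x)$, is a forward $(+)$ or backward $(-)$ coupling on $\mathcal P$. As $1$-jets at $x\in\mathcal P_\omega$,
\begin{equation}\label{mel}
\partial_{t_l}\Phi^\pm_t\big|_{t=0}=-\int_0^{\pm\infty}X_s^*\dot u[W(0)\varphi_{i_l}]\,ds .
\end{equation}
\end{lemma}
\begin{proof}
We treat the forward case. Constants multiplying $\epsilon$ in exponents are absolute. Put $c_1=cc_0$, with $c$ from Theorem~\ref{screened}.

Tameness gives $|u(y)|\le C\br y\dist(y,S)$. So by \eqref{block}, $X_s(x)$ is at distance at least $C^{-1}e^{-2\epsilon s}$ from the walls. By Theorem~\ref{screened}(i), the same holds for the walls of $\omega_t$ when $t$ is small. Consider the tube of half this radius around the streamline. Near $X_s(x)$, Lemma~\ref{deform}(b) bounds the derivatives of $u^t$ in $(t,y)$ up to order five by $Ce^{C\epsilon s}$. The mean value formula gives $|u^t-u|\le C|t|e^{-c_1s+C\epsilon s}$ there.

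Let $X^t$ be the flow of $u^t$, and put
\[
\Theta_n=X_{-n}\circ X^t_{-1}\circ X_{n+1},\qquad\text{so that}\qquad
X^t_{-n}\circ X_n=\Theta_0\circ\dots\circ\Theta_{n-1}.
\]
Solve for each of the three flows in $\Theta_n$, and for their derivatives, by variation of constants around the streamline of $x$. The propagators $DX_s(DX_{s'})^{-1}$, for $0\le s,s'\le n+1$, have norm at most $Ce^{2\epsilon n}$. It follows that $\Theta_n$ is defined on the neighbourhood of $\mathcal P_\omega$ of radius $r_n=C^{-1}e^{-C\epsilon n}$, with all trajectories inside the tubes. On that neighbourhood,
\[
\norm{X_n}_{C^4}+\norm{\Theta_n}_{C^4_{t,x}}\le Ce^{C\epsilon n},\qquad
|\Theta_n-\mathrm{id}|\le C|t|e^{-c_1n+C\epsilon n}.
\]

Multiply $\Theta_n-\mathrm{id}$ by a cutoff at scale $r_n$ that equals $1$ within $r_n/2$ of $\mathcal P_\omega$. This extends $\Theta_n$ to $\R^3$. For small $\epsilon$, interpolation gives
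\[
\norm{\Theta_n-\mathrm{id}}_{C^3_{t,x}}\le Ce^{-c_1n/5}.
\]
Hence $\Phi^{(n)}=\lim_N\Theta_n\circ\dots\circ\Theta_N$ exists in $C^2_{t,x}$, and $\norm{\Phi^{(n)}-\mathrm{id}}_{C^1_x}\le C|t|e^{-c_1n/5}$. Set $\Phi^+_t=\Phi^{(0)}$. It is a diffeomorphism for small $t$.

For $x\in\mathcal P_\omega$, the point $\Phi^{(n+1)}(x)$ lies well inside the region where the $n$-th cutoff equals $1$. So $X_n^t\circ\Phi^+_t=X_n\circ\Phi^{(n)}$ near $x$. This identity shows that the two streamlines approach each other exponentially fast and that $C_n\to I$ exponentially fast. It also gives $\Phi_t^+(x)$ and $H$ as limits that do not involve the cutoffs, so they are jointly measurable.

The vector $DX_n^t\big(Hu(x)-u^t(\Phi_t^+x)\big)$ is $O(e^{-c_1n/6})$, while $(DX_n^t)^{-1}=O(e^{\epsilon n})$. Hence $Hu=u^t$. By the Borel--Cantelli lemma, for almost every point $X_n(x)$ is eventually at distance at least $n^{-2}$ from the faces of the cells. So the two particles are eventually in the same cell, and Theorem~\ref{screened}(i) gives the first limit in \eqref{coup}.

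By Theorem~\ref{screened}(iii), $X^t$ is the flow of the medium $\omega_t$. By part (ii), and because $\Phi_t^+$ is a diffeomorphism, preimages of null sets are null. Finally, $\partial_{t_l}\Theta_n|_{t=0}=-\int_n^{n+1}X_s^*\dot u[W(0)\varphi_{i_l}]\,ds$. Summing over $n$ gives \eqref{mel}.
\end{proof}

Near a point $x$ where $u\ne0$, identify the planes $u^\perp$ with $\R^2$ by a smooth frame. For a diffeomorphism $\Psi$ close to the identity, restrict $D\Psi(x)$ to $u(x)^\perp$ and project it onto $u(\Psi x)^\perp$. Together with the point $\Psi(x)$, this defines
\[
[\Psi](x)\in\R^3\times\mathrm{PGL}_2(\R).
\]
For a vector field $w$ put $\mathcal Lw=\frac d{d\epsilon}[\mathrm{id}+\epsilon w](x)|_{\epsilon=0}\in\R^6$. This is a linear function of the $1$-jet of $w$ at $x$.

\begin{lemma}\label{span}
For almost every $(\omega,x)\in\mathcal P$, the vectors
\[
\mathcal L\int_\R X_s^*\dot u[W(0)\varphi_i]\,ds,\qquad i\ge1,
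\]
span $\R^6$.
\end{lemma}
\begin{proof}
Assume that the conclusion of Lemma~\ref{rough} holds for $\omega$, and let the covector $\theta$ annihilate these vectors. Choose $s_0$ so that $X_s(x)\notin\Lambda_{n_0^2+1}$ for $|s|\ge s_0$. Put
\[
f(w)=\theta\mathcal L\int_{-s_0}^{s_0}X_s^*w\,ds .
\]
This is a distribution of order at most one, carried by a compact arc in the fluid. The arc is simple, because the streamline escapes to infinity.

Consider the difference $\theta\mathcal L\int_\R X_s^*\dot u[W(0)\varphi_i]\,ds-f(\dot u[\varphi_i])$. It involves only $\dot u[\sum y_n]$ for $|s|\le s_0$ and the field in \eqref{tail} for $|s|>s_0$. By Lemma~\ref{decay} and \eqref{block}, it is a bounded linear functional $f'$ of $g_{n_0}=\tr_{n_0}\dot u[\varphi_i]$. So $f+f'\circ\tr_{n_0}$ annihilates every $\dot u[\varphi_i]$.

Let $v$ be the flow driven by this force. By \eqref{had}, $\nabla u:\nabla v=0$ on $\partial S_0$. The fluid part of $\Lambda_{n_0^2}$ remains connected when the arc is removed, so $v=0$ there by Theorem~\ref{uc}. Moreover $v$ is locally integrable, since the Oseen tensor and its gradient are. Hence $v=0$ near $x$ as a distribution. Thus $f(w)=0$ for every smooth divergence-free $w$ supported near $x$.

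Choose volume-preserving coordinates centred at $x$ in which $u=\partial_3$. Take the chart so small that the arc meets it only in the $x_3$-axis. Let $\int\phi=1$, let $\chi=1$ near $0$, and test with
\[
w=\phi(x_3)\,(-\partial_2\psi,\partial_1\psi,0),\qquad
w=\operatorname{curl}\big(0,\ \phi(x_3)\,x_1\chi(x_1,x_2),\ 0\big),
\]
where $\psi=\psi(x_1,x_2)$ and all supports are small. Near $x$, the integrals $\int X_s^*w\,ds$ are $(-\partial_2\psi,\partial_1\psi,0)$ and $(0,0,1)$. Their values at $x$ span $\R^3$. Those that vanish at $x$ induce every traceless matrix on $\R^3/\R u$. So their images under $\mathcal L$ span $\R^6$, and $\theta=0$.
\end{proof}

\begin{theorem}\label{main}
Consider any medium as in Section~\ref{defs} and any direction $\be$. Almost surely, for almost every $x\in\R^3$,
\[
\lim_{s\to\infty}\frac{X_s(x)}s\ne0\quad\Longrightarrow\quad
\lim_{s\to\infty}\frac1s\log\norm{DX_s(x)}>0 .
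\]
\end{theorem}
\begin{proof}
Suppose that $Z\cap\{U\ne0\}$ has positive measure. Choose in turn $\Omega_*$, $c_0$, $\epsilon$ and $A_1$ so that \eqref{block} holds on a set $\mathcal P$ of positive measure. After shrinking $\mathcal P$, the same six indices $i_1,\dots,i_6$ give a basis in Lemma~\ref{span} at every point of $\mathcal P$. Use these indices in Theorem~\ref{screened}.

By Lemmas~\ref{inv} and~\ref{holo} and Fubini's theorem, we can fix $\omega$ with $|\mathcal P_\omega|>0$ such that
\[
\nu(\omega_t,\Phi_t^\pm x)=D\Phi^\pm_t(x)_*\,\nu(\omega,x)
\]
for both signs and almost every $(t,x)$ with $t$ small and $x\in\mathcal P_\omega$. Put $\Psi_t=(\Phi_t^+)^{-1}\circ\Phi_t^-$. Then
\begin{equation}\label{contra}
\nu(\omega,\Psi_tx)=D\Psi_t(x)_*\,\nu(\omega,x)
\end{equation}
for almost every $(t,x)$ such that $x$ and $\Psi_tx$ lie in $\mathcal P_\omega$.

Take a compact set $\mathcal C\subset\mathcal P_\omega$ of positive measure and small diameter. By \eqref{mel}, as $1$-jets at points of $\mathcal C$,
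\[
\partial_{t_l}\Psi_t|_{t=0}=\int_\R X_s^*\dot u[W(0)\varphi_{i_l}]\,ds .
\]
So for $x\in\mathcal C$, the $C^1$ map $t\mapsto[\Psi_t](x)$ has invertible derivative at $0$. By compactness, the derivative is invertible on a ball independent of $x$.

We have $|\mathcal C\cap\Psi_t^{-1}\mathcal C|\to|\mathcal C|$ as $t\to0$. By Fubini's theorem, there is $x\in\mathcal C$ for which \eqref{contra} holds on a set of $t$ of positive measure in that ball. Consequently the set
\[
\big\{(y,B)\in\mathcal P_\omega\times\mathrm{PGL}_2(\R):\ B_*\nu(\omega,x)=\nu(\omega,y)\big\}
\]
has positive measure. But for each $y$, its section is empty or a coset of the stabilizer of $\nu(\omega,x)$. This stabilizer is a closed subgroup. It is Haar null, because $\mathrm{PSL}_2(\R)$ preserves no probability measure on the projective line. This is a contradiction.
\end{proof}

\subsection{Representation of the permeability by chaotic streamlines}
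\begin{corollary}\label{flux}
The permeability satisfies
\[
\bK\be=\E\int_{Q\cap\{\lambda>0\}}u\,dx .
\]
Almost surely, the chaotic set $\{\lambda>0\}$ has volume fraction
\[
\phi_c\ \ge\ \frac{|\bK\be|^2}{\E\int_Q|u|^2}\ >\ 0 .
\]
\end{corollary}
\begin{proof}
The set $\{\lambda=0\}$ is invariant, and $U$ is the time average of $u$. So $u$ and $U$ have the same integral over it, and this integral is zero by Theorem~\ref{main}. By the spatial ergodic theorem, $\phi_c=\E|Q\cap\{\lambda>0\}|$. The bound now follows from the Cauchy--Schwarz inequality and $\kappa>0$.
\end{proof}

If $\phi$ is the porosity, then $\alpha_0=\phi\,\E\int_Q|u|^2/|\bK\be|^2$ is the static viscous tortuosity. For an isotropic material it is read from the first two low-frequency coefficients of the dynamic permeability, that is, from two moments of the Stieltjes measure of \cite{AT,Ou}. The corollary says that at least a fraction $1/\alpha_0$ of the pore fluid moves chaotically.

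\section{Conclusion and future work}
For random arrays of inclusions with rough walls, chaotic advection is inherent to steady Stokes flow. It occurs at every porosity, for every direction of forcing and for every positive amplitude of the roughness. It involves all the streamlines that contribute to the permeability. Contacts between grains are not needed.

The theorem has limits. It says nothing about streamlines with zero mean velocity, such as those in closed eddies, and it gives no numerical lower bound for $\lambda$. It does not cover touching grains or exactly spherical ones. Roughness enters only through Theorem~\ref{uc}, so a substitute for that theorem would open the way to smoother random shapes.

It remains open whether the streamlines with $U\ne0$ form a single ergodic component. If they do, $\lambda$ is constant on them, and each travels with velocity $\bK\be$ divided by their volume fraction.

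\begin{thebibliography}{99}
\bibitem{Al} G.~Allaire, Homogenization of the Stokes flow in a connected porous medium, \emph{Asymptotic Anal.} 2 (1989), 203--222.
\bibitem{At} G.~Atkinson, Recurrence of co-cycles and random walks, \emph{J. London Math. Soc.} 13 (1976), 486--488.
\bibitem{AT} M.~Avellaneda and S.~Torquato, Rigorous link between fluid permeability, electrical conductivity, and relaxation times for transport in porous media, \emph{Phys. Fluids A} 3 (1991), 2529--2540.
\bibitem{AV} A.~Avila and M.~Viana, Extremal Lyapunov exponents: an invariance principle and applications, \emph{Invent. Math.} 181 (2010).
\bibitem{BBP} J.~Bedrossian, A.~Blumenthal and S.~Punshon-Smith, Lagrangian chaos and scalar advection in stochastic fluid mechanics, \emph{J. Eur. Math. Soc.} 24 (2022); arXiv:1809.06484.
\bibitem{BK} A.~Yu.~Beliaev and S.~M.~Kozlov, Darcy equation for random porous media, \emph{Comm. Pure Appl. Math.} 49 (1996), 1--34.
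\bibitem{BOZ} C.~Bi, M.-J.~Y.~Ou and S.~Zhang, Integral representation of hydraulic permeability, \emph{Proc. Roy. Soc. Edinburgh Sect. A}, doi:10.1017/prm.2022.25; arXiv:2101.11862.
\bibitem{Bo} C.~Borell, Convex measures on locally convex spaces, \emph{Ark. Mat.} 12 (1974), 239--252.
\bibitem{BBLM} S.~Boucheron, O.~Bousquet, G.~Lugosi and P.~Massart, Moment inequalities for functions of independent random variables, \emph{Ann. Probab.} 33 (2005), 514--560.
\bibitem{CKL} Y.~Chitour, D.~Kateb and R.~Long, Generic properties of the spectrum of the Stokes system with Dirichlet boundary condition in $\R^3$, arXiv:1303.4358.
\bibitem{CR} W.~Cooperman and K.~Rowan, Exponential scalar mixing for the 2D Navier--Stokes equations with degenerate stochastic forcing, arXiv:2408.02459.
\bibitem{DG} M.~Duerinckx and A.~Gloria, Quantitative homogenization theory for random suspensions in steady Stokes flow, \emph{J. \'Ec. polytech. Math.} 9 (2022).
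\bibitem{FS} J.~Fr\"ohlich and T.~Spencer, Absence of diffusion in the Anderson tight binding model for large disorder or low energy, \emph{Comm. Math. Phys.} 88 (1983), 151--184.
\bibitem{Fu} H.~Furstenberg, Noncommuting random products, \emph{Trans. Amer. Math. Soc.} 108 (1963), 377--428.
\bibitem{GM} M.~Giaquinta and G.~Modica, Non linear systems of the type of the stationary Navier--Stokes system, \emph{J. Reine Angew. Math.} 330 (1982), 173--214.
\bibitem{HLTML} J.~Heyman, D.~R.~Lester, R.~Turuban, Y.~M\'eheust and T.~Le Borgne, Stretching and folding sustain microscale chemical gradients in porous media, \emph{Proc. Natl. Acad. Sci. USA} 117 (2020), 13359--13365.
\bibitem{Le} F.~Ledrappier, Positivity of the exponent for stationary sequences of matrices, in \emph{Lyapunov Exponents}, Lecture Notes in Math. 1186, Springer, 1986, 56--73.
\bibitem{LHML} D.~R.~Lester, J.~Heyman, Y.~M\'eheust and T.~Le Borgne, A unified theory for chaotic mixing in porous media: from pore networks to granular systems, arXiv:2412.05429.
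\bibitem{LMT} D.~R.~Lester, G.~Metcalfe and M.~G.~Trefry, Is chaotic advection inherent to porous media flow?, \emph{Phys. Rev. Lett.} 111 (2013), 174101.
\bibitem{Ou} M.-J.~Y.~Ou, On reconstruction of dynamic permeability and tortuosity from data at distinct frequencies, \emph{Inverse Problems} 30 (2014), 095002.
\bibitem{SLMLM} M.~Souzy, H.~Lhuissier, Y.~M\'eheust, T.~Le Borgne and B.~Metzger, Velocity distributions, dispersion and stretching in three-dimensional porous media, \emph{J. Fluid Mech.} 891 (2020), A16.
\bibitem{Sz} A.-S.~Sznitman, Vacant set of random interlacements and percolation, \emph{Ann. of Math.} 171 (2010), 2039--2087.
\bibitem{Ta} L.~Tartar, Incompressible fluid flow in a porous medium: convergence of the homogenization process, appendix to E.~Sanchez-Palencia, \emph{Non-Homogeneous Media and Vibration Theory}, Springer, 1980.
\bibitem{TLLM} R.~Turuban, D.~R.~Lester, T.~Le Borgne and Y.~M\'eheust, Space-group symmetries generate chaotic fluid advection in crystalline granular media, \emph{Phys. Rev. Lett.} 120 (2018), 024501.
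\end{thebibliography}

\end{document}
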